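\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{notation}{Notation}
\newtheorem{problem}{Problem}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Two weight boundedness under changes of variable]{A geometric two weight
theorem for the Hilbert transform with biLipschitz changes of variable, Cauchy
integrals and a converse to sparse domination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ and $\omega$ be locally finite positive Borel measures on the line,
and let $1<p<\infty$. We show that the Hilbert transform is bounded from
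$L^{p}(\Omega_{\ast}\sigma)$ to $L^{p}(\Omega_{\ast}\omega)$ for every
biLipschitz map $\Omega$ if and only if \emph{every} Calder\'{o}n-Zygmund
operator is bounded from $L^{p}(\sigma)$ to $L^{p}(\omega)$. The same pairs solve
the two weight problem for Cauchy integrals on Lipschitz graphs, and for the
first Calder\'{o}n commutators. When there are no common point masses, they are
characterized by two explicit conditions in which only masses of intervals
appear. These form the weakest biLipschitz invariant sufficient condition for
the Hilbert transform. The proof rests on a converse to sparse domination that
holds for each individual pair of positive measures with separated supports.

In $\R^{n}$ we deduce that a bump condition which suffices for one Riesz
transform suffices for all Calder\'{o}n-Zygmund operators. We also show that the
quasienergy conditions of Sawyer, Shen and Uriarte-Tuero are necessary for
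biLipschitz stable boundedness of the $\alpha$-fractional Riesz vector when
$\alpha\neq1$. We do not obtain the full characterization when $n\geq2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines how much of the two weight theory of the Hilbert transform
$H$ is geometric. With one weight all of it is: the $A_{p}$ condition involves
only masses of intervals, it is necessary for $H$ \cite{HuMuWh}, and it is
sufficient for every Calder\'{o}n-Zygmund operator \cite{CoFe}. With two weights,
the characterization of the $L^{2}$ inequality in \cite{LaSaShUr}, \cite{Lac} and
\cite{Hyt} contains testing conditions in which $H$ itself appears. We prove that
both features of the one weight theory return as soon as the inequality is
required to survive biLipschitz changes of variable. The Hilbert transform then
controls all Calder\'{o}n-Zygmund operators, and the admissible pairs are
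described by a condition without cancellation.

\begin{definition}
A bijection $\Omega$ of $\R^{n}$ is \emph{biLipschitz} if $\Omega$ and
$\Omega^{-1}$ are Lipschitz. We write $\Omega_{\ast}\sigma(E)\equiv
\sigma(\Omega^{-1}E)$. The \emph{$\Omega$-quasicubes} are the images $J=\Omega Q$
of cubes, with $\ell(J)\equiv\ell(Q)$, $c_{J}\equiv\Omega c_{Q}$ and
$2J\equiv\Omega(2Q)$.
\end{definition}

Sawyer, Shen and Uriarte-Tuero \cite{SaShUr} proved a $T1$ theorem in $\R^{n}$
with testing over quasicubes, under Muckenhoupt and quasienergy side conditions,
and asked whether the latter are necessary. They are not necessary for the Riesz
transforms of a fixed pair, as Sawyer showed in \cite{Saw2}, where he also gave a
weak converse using twisted localizations. They are necessary in special
geometries, for instance when one measure lies on a $C^{1,\mathrm{Dini}}$ curve
\cite{LiShSaWi}. The closest earlier work to ours is that of Alexis, Luna-Garcia,
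Sawyer and Uriarte-Tuero \cite{AlLuSaUr} on stability under changes of variable.
They showed that the two weight inequality for an individual Riesz transform is
stable for $A_{\infty}$ weights and unstable for doubling weights.
Theorem \ref{main} identifies all stable pairs on the line. It may be compared
with Tolsa's theorem \cite{Tol} that, for \emph{one} measure, $L^{2}$ boundedness
of the Cauchy transform is always biLipschitz stable.

A second line of work gives geometric sufficient conditions, such as the bump and
entropy conditions of \cite{Ler1}, \cite{NaReTrVo} and \cite{TrVo}. These can be
proved by dominating the singular integral by positive sparse operators. Showing
that a geometric condition is \emph{not} sufficient for $H$ has been much harder.
It has required either Nazarov's remodeling \cite{Naz}, \cite{KaTr}, or a special
construction for each problem \cite{ReTh}, \cite{ReSc}, \cite{LeNaOm}. Our theorem
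makes this step automatic. If a biLipschitz invariant condition does not suffice
for sparse operators, then it does not suffice for $H$.

\begin{example}
Let $\mu$ be Lebesgue measure on $\{\delta\leq|y|\leq1\}$ and let $\nu$ be the
unit mass at $0$. Sparse forms on $(\mu,\nu)$ can be as large as
$\log\frac{1}{\delta}$, while $\int H\mu\,d\nu=0$ by symmetry. The map
$\Omega(x)=x+\varepsilon|x|$ destroys the cancellation:
\begin{equation*}
\int H(\Omega_{\ast}\mu)\,d(\Omega_{\ast}\nu)
=\frac{2\varepsilon}{1-\varepsilon^{2}}\log\frac{1}{\delta}.
\end{equation*}
\end{example}

Theorem \ref{converse} says that for \emph{any} two positive measures with
separated supports, a single small change of variable does this at all locations
and scales at once. To find it, we complete the product $Z$ of the two Poisson
integrals to a complex function $W=Z+iS$, where the boundary value of $S$ is the
first variation of $H$. Although $W$ is not holomorphic, a quantity comparable to
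$|W|^{1/2}$ is subharmonic. Using subharmonicity below the exponent $1$ to control
a maximal function in $L^{1}$ is the method of Stein and Weiss \cite{StWe}, and the
first variation of $H$ is Calder\'{o}n's commutator \cite{Cal}.

\begin{notation}
Cubes have sides parallel to the axes, and are half open unless we say otherwise.
For a positive measure $\mu$ we write $|Q|_{\mu}\equiv\mu(Q)$ and
$\langle\mu\rangle_{Q}\equiv|Q|_{\mu}/|Q|$. The letter $\mathcal{D}$ denotes a
dyadic grid, and $M$ is the Hardy-Littlewood maximal operator.
\end{notation}

\section{Statements of results}

Throughout, $\sigma$ and $\omega$ are locally finite positive Borel measures,
$1<p<\infty$, and $p'=\frac{p}{p-1}$.

\subsection{Standard singular integrals and the norm inequality}

A \emph{Calder\'{o}n-Zygmund operator} on $\R^{n}$ is a bounded operator $T$ on
$L^{2}(dx)$ that is represented off the diagonal by a kernel $K$ with
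\begin{align*}
|K(x,y)| &\leq C_{CZ}|x-y|^{-n},\\
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')| &\leq C_{CZ}\frac{|x-x'|^{\delta}}{|x-y|^{n+\delta}},
\qquad |x-x'|\leq\tfrac12|x-y|,
\end{align*}
for some $\delta>0$. We use the same symbol for an operator and its kernel. Call
two finite measures $\mu,\nu$ \emph{separated} if they have disjoint compact
supports, and in that case set
\begin{equation*}
\langle T\mu,\nu\rangle\equiv\iint T(x,y)\,d\mu(y)\,d\nu(x).
\end{equation*}

\begin{definition}
$\mathfrak{N}_{T}(\sigma,\omega)$ is the best constant in
\begin{equation}\label{norm}
|\langle T(f\sigma),g\omega\rangle|\leq\mathfrak{N}_{T}(\sigma,\omega)
\|f\|_{L^{p}(\sigma)}\|g\|_{L^{p'}(\omega)},
\end{equation}
taken over bounded Borel functions $f,g$ that vanish outside disjoint compact
sets.
\end{definition}

This definition needs no truncations, and it is implied by uniform boundedness of
the truncations (compare \cite{LiTr}). Remark \ref{trunc} below shows that our
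conclusions hold for smooth truncations as well.

\subsection{Changes of variable, Cauchy integrals and commutators}

For a complex valued Lipschitz function $A$ on $\R$ define
\begin{equation*}
C_{A}(x,y)\equiv\frac{A(x)-A(y)}{(x-y)^{2}},\qquad
H_{A}(x,y)\equiv\frac{1}{x-y+A(x)-A(y)},
\end{equation*}
the second when $\|A'\|_{\infty}\leq\frac12$. Thus $H=H_{0}$. If $A$ is real,
then $H_{iA}$ is the Cauchy integral on the graph of $A$, and
\begin{equation}\label{push}
\mathfrak{N}_{H_{A}}(\sigma,\omega)
=\mathfrak{N}_{H}(\Omega_{\ast}\sigma,\Omega_{\ast}\omega),
\qquad\Omega(x)=x+A(x).
\end{equation}
By \cite{Cal} and \cite{CoMcMe}, $C_{A}$ and $H_{A}$ are Calder\'{o}n-Zygmund
operators, with absolute bounds for all complex $A$ with
$\|A'\|_{\infty}\leq\frac12$. Let $\mathcal{X}$ be the Banach space of real
$A\in C^{1}(\R)$ such that $A(0)=0$ and $A'$ vanishes at infinity, with norm
$\|A'\|_{\infty}$.

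\subsection{The bilinear maximal function and the geometric conditions}

For measures $\mu,\nu$ on $\R^{n}$ let
\begin{equation*}
\mathcal{M}(\mu,\nu)(x)\equiv\sup_{Q\ni x}\langle|\mu|\rangle_{Q}\langle|\nu|\rangle_{Q},
\qquad
\Lambda(\mu,\nu)\equiv\int_{\R^{n}}\mathcal{M}(\mu,\nu)\,dx.
\end{equation*}
It is well known that $\Lambda(\mu,\nu)$ is comparable to the supremum of the
sparse forms $\sum_{Q}\langle|\mu|\rangle_{Q}\langle|\nu|\rangle_{Q}|Q|$, see e.g.
\cite{CuDiOu}. Let $\mathfrak{M}(\sigma,\omega)$ be the best constant in
\begin{equation}\label{maxineq}
\Lambda(f\sigma,g\omega)\leq\mathfrak{M}(\sigma,\omega)
\|f\|_{L^{p}(\sigma)}\|g\|_{L^{p'}(\omega)},
\end{equation}
taken over the same $f,g$ as in (\ref{norm}).

For a cube $J$ in a dyadic grid $\mathcal{D}$ set
\begin{equation*}
z_{J}\equiv\langle\sigma\rangle_{J}\langle\omega\rangle_{J},\qquad
\lambda(J)\equiv\int_{J}\ \sup_{L\in\mathcal{D}:\ x\in L\subset J}z_{L}\ dx.
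\end{equation*}

\begin{definition}
The \emph{geometric constants} of the pair $(\sigma,\omega)$ are given by
\begin{align*}
\mathfrak{G}^{p}&\equiv\sup_{\mathcal{D}}\sup_{I\in\mathcal{D}}\frac{1}{|I|_{\sigma}}
\int_{I}\ \sup_{J\in\mathcal{D}:\ x\in J\subset I}
\left(\frac{\lambda(J)}{|J|_{\omega}}\right)^{p}d\omega(x),\\
(\mathfrak{G}^{\ast})^{p'}&\equiv\sup_{\mathcal{D}}\sup_{I\in\mathcal{D}}\frac{1}{|I|_{\omega}}
\int_{I}\ \sup_{J\in\mathcal{D}:\ x\in J\subset I}
\left(\frac{\lambda(J)}{|J|_{\sigma}}\right)^{p'}d\sigma(x),
\end{align*}
where $0/0=0$.
\end{definition}

If $\lambda(J)$ is replaced by the smaller number $z_{J}|J|$, these become the
dyadic forms of Sawyer's conditions \cite{Saw1} for the maximal function.

\subsection{Statement of the Theorem}

\begin{theorem}\label{main}
Let $\sigma$ and $\omega$ be locally finite positive Borel measures on $\R$, with
common point masses allowed. Let $1<p<\infty$ and fix $\zeta\in\{1,i\}$. The
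following are equivalent.
\begin{enumerate}
\item $\mathfrak{N}_{H}(\Omega_{\ast}\sigma,\Omega_{\ast}\omega)<\infty$ for every
biLipschitz map $\Omega$ of $\R$.
\item $\mathfrak{N}_{H_{\zeta A}}(\sigma,\omega)<\infty$ for all $A$ in a
nonmeager subset of the ball $\{A\in\mathcal{X}:\|A'\|_{\infty}<\frac18\}$.
\item $\mathfrak{N}_{C_{A}}(\sigma,\omega)<\infty$ for every $A\in\mathcal{X}$.
\item $\mathfrak{N}_{T}(\sigma,\omega)<\infty$ for every Calder\'{o}n-Zygmund
operator $T$.
\item $\mathfrak{M}(\sigma,\omega)<\infty$.
\end{enumerate}
Moreover, there are absolute constants $c,C>0$ such that
\begin{equation}\label{quant}
c\,\varepsilon\,\mathfrak{M}(\sigma,\omega)\leq
\sup_{A\in\mathcal{X}:\ \|A'\|_{\infty}\leq\varepsilon}
\mathfrak{N}_{H_{\zeta A}}(\sigma,\omega)\leq C\,\mathfrak{M}(\sigma,\omega),
\qquad0<\varepsilon\leq\tfrac12 .
\end{equation}
If $\sigma$ and $\omega$ have no common point masses, then (1)--(5) are also
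equivalent to
\begin{enumerate}
\item[(6)] $\mathfrak{G}+\mathfrak{G}^{\ast}<\infty$,
\end{enumerate}
and $\mathfrak{M}(\sigma,\omega)\approx\mathfrak{G}+\mathfrak{G}^{\ast}$ with
constants depending only on $p$.
\end{theorem}

The equivalence of (4) and (5) is essentially known. One direction is sparse
domination, and the other holds because a smoothed sparse operator is itself a
Calder\'{o}n-Zygmund operator. The main assertion is that each of (1), (2) and (3)
implies (5). It comes from the following theorem, which involves no weights.

\begin{theorem}[Converse to sparse domination]\label{converse}
There are absolute constants $c,\varepsilon_{0}>0$ with the following property.
For every pair of separated positive measures $\mu,\nu$ on $\R$ there is
$A\in\mathcal{X}$ with $\|A'\|_{\infty}\leq1$ such that
\begin{equation*}
|\langle C_{A}\mu,\nu\rangle|\geq c\,\Lambda(\mu,\nu)\quad\text{and}\quad
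|\langle H_{\tau A}\mu,\nu\rangle-\langle H\mu,\nu\rangle|\geq c\,|\tau|\,\Lambda(\mu,\nu)
\end{equation*}
for all $\tau\in\mathbb{C}$ with $|\tau|\leq\varepsilon_{0}$.
\end{theorem}

\begin{corollary}
Let $\mathcal{W}$ be a class of pairs of measures on $\R$ that is preserved by
biLipschitz maps. Then $H$ is bounded for every pair in $\mathcal{W}$ if and only
if $\mathfrak{M}$ is finite for every pair in $\mathcal{W}$.
\end{corollary}

\begin{remark}
There are pairs for which $H$ is bounded although the pivotal condition, and hence
the inequality for $M$, fails \cite{LaSaUr2}. So (5) is strictly stronger than
boundedness of $H$. By (2), whenever (5) fails, the inequality for $H$ is
destroyed by a generic $C^{1}$ diffeomorphism near the identity.
\end{remark}

\begin{remark}
Theorem \ref{converse} concerns individual measures. Hence the proof of
(\ref{quant}) is unchanged if the norms of $L^{p}(\sigma)$ and $L^{p'}(\omega)$
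are replaced by any two lattice norms. This covers $L^{p}\to L^{q}$, weak type
$(p,p)$, Lorentz and Orlicz inequalities.
\end{remark}

\subsection{Higher dimensions}

For $0\leq\alpha<n$ let $R_{j}^{\alpha}$ have kernel $K_{j}(x-y)$, where
$K_{j}(x)=x_{j}|x|^{\alpha-n-1}$. Call a Borel map $\Phi:\R^{n}\to\R^{n}$
\emph{$\kappa$-regular} if for each cube $Q$ there is a closed cube
$Q^{\ast}\supset\Phi(Q)$ with
\begin{equation}\label{regular}
\langle h\circ\Phi\rangle_{Q}\leq\kappa\langle h\rangle_{Q^{\ast}}
\qquad\text{for all Borel }h\geq0.
\end{equation}

\begin{theorem}\label{transfer}
Let $\sigma,\omega$ be nonnegative locally integrable functions on $\R^{n}$, and
let $\kappa=6\cdot4^{n}$. Suppose that
$\mathfrak{N}_{R_{1}^{0}}(\sigma\circ\Phi,\omega\circ\Phi)\leq N$ for every
$\kappa$-regular $\Phi$. Then $\mathfrak{M}(\sigma,\omega)\leq C_{n}N$, and so
$\mathfrak{N}_{T}(\sigma,\omega)\leq C_{T}N$ for every Calder\'{o}n-Zygmund
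operator $T$ on $\R^{n}$.
\end{theorem}

By convexity, (\ref{regular}) also holds for every Orlicz average. So composition
with $\Phi$ increases any bump constant, joint or separated, by at most a fixed
factor, and the same is true of the $A_{p}$ and $A_{1}$ constants. Thus a bound
for one Riesz transform in terms of such a constant yields a bound of the same
form for all Calder\'{o}n-Zygmund operators.

Our last result answers the stable form of the question in \cite{SaShUr}. The
standard Poisson integral on a quasicube $J$ is
\begin{equation*}
\mathrm{P}^{\alpha}(J,\mu)\equiv\int_{\R^{n}}
\frac{\ell(J)}{(\ell(J)+|y-c_{J}|)^{n+1-\alpha}}\,d\mu(y).
\end{equation*}

\begin{theorem}\label{energy}
Let $p=2$, $0\leq\alpha<n$, $\alpha\neq1$ and $0<\varepsilon\leq\frac12$. Suppose
that $\mathfrak{N}_{R_{j}^{\alpha}}(\Omega_{\ast}\sigma,\Omega_{\ast}\omega)\leq N$
for $1\leq j\leq n$ and all $\Omega$ with
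$\|\Omega-\mathrm{id}\|_{Lip}\leq\varepsilon$. Let $\Omega_{0}$ be any biLipschitz
map, and let $\mathcal{J}$ be a family of $\Omega_{0}$-quasicubes with
$\sum_{J\in\mathcal{J}}\one_{2J}\leq\beta$. Then for $0\leq h\in L^{2}(\sigma)$,
\begin{equation}\label{pivotal}
\sum_{J\in\mathcal{J}}\mathrm{P}^{\alpha}\left(J,\one_{(2J)^{c}}h\sigma\right)^{2}|J|_{\omega}
\leq CN^{2}\|h\|_{L^{2}(\sigma)}^{2},
\end{equation}
where $C$ depends only on $n,\alpha,\varepsilon,\beta$ and $\Omega_{0}$. In
particular the deep and refined quasienergy conditions of \cite{SaShUr} hold,
and so do their duals.
\end{theorem}

\begin{problem}
For $n\geq2$, does biLipschitz stable boundedness of the Riesz vector imply
$\mathfrak{M}(\sigma,\omega)<\infty$? We have not proved this. Our argument uses
that on the line every bounded function is the derivative of a Lipschitz
function.
\end{problem}

\section{Proof of Theorem \ref{main}: preliminaries}

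The implications are arranged as follows:
\begin{equation*}
\fbox{$
\begin{array}{ccccccc}
(5) & \Longrightarrow & (4) & \Longrightarrow & (1),\ (2),\ (3) & \Longrightarrow & (5)\\
\Updownarrow & \fbox{Lemma \ref{upper}} &  &  &  & \fbox{Theorem \ref{converse}} & \\
(6) & \fbox{Proposition \ref{geom}} &  &  &  &  &
\end{array}$}
\end{equation*}
Condition (4) implies (1), (2) and (3) because all the kernels involved belong to
Calder\'{o}n-Zygmund operators. For (1) the kernel is $(\Omega x-\Omega y)^{-1}$,
which is bounded on $L^{2}(dx)$ by a change of variable.

\subsection{Sparse domination for measures}

\begin{lemma}\label{upper}
Let $T$ be a Calder\'{o}n-Zygmund operator on $\R^{n}$, and let $\mu,\nu$ be
separated. Then
\begin{equation*}
|\langle T\mu,\nu\rangle|\leq C_{T}\,\Lambda(\mu,\nu)<\infty,
\end{equation*}
where $C_{T}$ depends only on $n$, $\delta$, $C_{CZ}$ and the norm of $T$ on
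$L^{2}(dx)$.
\end{lemma}

\begin{proof}
A cube that meets both supports has side length bounded below. So
$\mathcal{M}(\mu,\nu)$ is bounded and is $O(|x|^{-2n})$ at infinity, and
$\Lambda(\mu,\nu)<\infty$.

Let $F,G$ be bounded functions with compact support. The sparse domination
theorem \cite{Ler1}, \cite{Ler2} provides a family $\mathcal{S}$ of cubes with
pairwise disjoint subsets $E_{Q}\subset Q$, $|E_{Q}|\geq c_{n}|Q|$, such that
\begin{equation*}
\left|\int(TF)\,G\,dx\right|\lesssim
\sum_{Q\in\mathcal{S}}\langle|F|\rangle_{Q}\langle|G|\rangle_{Q}|Q|
\lesssim\sum_{Q\in\mathcal{S}}\int_{E_{Q}}\mathcal{M}(F,G)\,dx\leq\Lambda(F,G).
\end{equation*}
Apply this to mollifications $F,G$ of $\mu,\nu$ at a small scale $r$. A cube that
meets the supports of both $F$ and $G$ has side length greater than $r$. For such
a cube $\int_{Q}|F|\leq|\mu|(3Q)$ and $\int_{Q}|G|\leq|\nu|(3Q)$. Hence
$\mathcal{M}(F,G)\leq9^{n}\mathcal{M}(\mu,\nu)$. Now let $r\to0$ and use the
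continuity of the kernel off the diagonal.
\end{proof}

This proves that (5) implies (4), and it gives the upper bound in (\ref{quant}).

\subsection{Random colourings}

\begin{lemma}\label{colour}
Let $\mu,\nu$ be finite measures with compact support in $\R^{n}$, and let $k$ be
a bounded Borel function. Suppose that $k$ vanishes on the diagonal, or that $\mu$
and $\nu$ have no common point masses. Then
\begin{equation*}
\left|\iint k\,d\mu\,d\nu\right|\leq4\sup_{E,E'}
\left|\int_{E'}\int_{E}k(x,y)\,d\mu(y)\,d\nu(x)\right|,
\end{equation*}
where the supremum is over disjoint compact sets $E,E'$.
\end{lemma}

\begin{proof}
Colour the dyadic cubes of side $2^{-j}$ red or blue, independently and with equal
probabilities. By inner regularity, the integral over red $y$ and blue $x$ is at
most the supremum in absolute value. Its expectation is one quarter of the
integral over the pairs $(x,y)$ lying in different cubes. As $j\to\infty$ these
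pairs exhaust the complement of the diagonal, and the diagonal contributes
nothing.
\end{proof}

\begin{remark}\label{trunc}
The smooth truncations of a Calder\'{o}n-Zygmund operator are
Calder\'{o}n-Zygmund operators with uniform constants. Their kernels are bounded
and vanish on the diagonal. By Lemmas \ref{upper} and \ref{colour}, condition (5)
therefore makes them uniformly bounded from $L^{p}(\sigma)$ to $L^{p}(\omega)$,
with no restriction on supports.
\end{remark}

\section{The Subharmonicity Lemma}

Fix separated positive measures $\mu,\nu$ on $\R$, both nonzero. Define
\begin{equation*}
s(x)\equiv\iint\frac{\one_{\{a<x<b\}}-\one_{\{b<x<a\}}}{(a-b)^{2}}\,d\mu(a)\,d\nu(b).
\end{equation*}
This function is bounded with compact support, and Fubini's theorem gives
\begin{equation}\label{duality}
\langle C_{A}\mu,\nu\rangle=\int_{\R}A'(x)\,s(x)\,dx.
\end{equation}
The two terms in $s$ have opposite signs. The next proposition shows that they
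can never cancel below the size of the sparse form.

\begin{proposition}\label{pointwise}
We have $\mathcal{M}(\mu,\nu)\leq18\pi\big(M\sqrt{|s|}\big)^{2}$ on $\R$.
Consequently $\Lambda(\mu,\nu)\leq C_{1}\|s\|_{L^{1}}$ with an absolute constant
$C_{1}$.
\end{proposition}

\subsection{A conjugate function for a product of Poisson integrals}

For $z=x+it$ with $t>0$, and for real $a\neq b$, let
\begin{equation*}
P_{a}(z)\equiv\frac{t}{|z-a|^{2}},\qquad
\theta=\theta(z;a,b)\equiv\arg(z-b)-\arg(z-a),
\end{equation*}
with both arguments taken in $(0,\pi)$. Since
$\operatorname{Im}\big[(z-b)\overline{(z-a)}\big]=t(b-a)$, we have
\begin{equation}\label{sine}
P_{a}P_{b}=\frac{\sin^{2}\theta}{(a-b)^{2}}.
\end{equation}
Let $u\equiv\int P_{a}\,d\mu(a)$ and $v\equiv\int P_{b}\,d\nu(b)$, which are
positive harmonic functions. Define
\begin{equation*}
Z\equiv uv=\iint\frac{\sin^{2}\theta}{(a-b)^{2}}\,d\mu(a)\,d\nu(b),\qquad
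S\equiv\iint\frac{\theta-\sin\theta\cos\theta}{(a-b)^{2}}\,d\mu(a)\,d\nu(b),
\end{equation*}
and $W\equiv Z+iS$. Then $W$ is smooth and bounded in the upper half plane, and
$\re W>0$. If $x\notin\{a,b\}$, then $\theta$ tends to
$\pi(\one_{\{a<x<b\}}-\one_{\{b<x<a\}})$ as $t\to0$. So by dominated convergence
\begin{equation}\label{boundary}
\lim_{t\to0}W(x+it)=i\pi s(x)\qquad\text{whenever }x\text{ is not an atom of }\mu+\nu.
\end{equation}

\begin{lemma}\label{pde}
In the upper half plane,
\begin{equation}\label{harmonicmap}
2Z\,\Delta W=\nabla W\cdot\nabla W
=|\nabla Z|^{2}-|\nabla S|^{2}+2i\,\nabla Z\cdot\nabla S.
\end{equation}
\end{lemma}

\begin{proof}
Write $(\xi_{1},\xi_{2})^{\perp}=(-\xi_{2},\xi_{1})$. The function
$\log\frac{z-b}{z-a}=\frac12\log\frac{P_{a}}{P_{b}}+i\theta$ is holomorphic, so
$2\nabla\theta=\big(\nabla\log\frac{P_{a}}{P_{b}}\big)^{\perp}$. The derivative of
$\theta-\sin\theta\cos\theta$ is $2\sin^{2}\theta$. Hence by (\ref{sine}),
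\begin{equation*}
\nabla\,\frac{\theta-\sin\theta\cos\theta}{(a-b)^{2}}
=2P_{a}P_{b}\nabla\theta=(P_{b}\nabla P_{a}-P_{a}\nabla P_{b})^{\perp}.
\end{equation*}
The right side is bilinear in $P_{a}$ and $P_{b}$. Integrating in $a$ and $b$
therefore gives
\begin{equation*}
\nabla S=(v\nabla u-u\nabla v)^{\perp}=Z\left(\nabla\log\frac{u}{v}\right)^{\perp}.
\end{equation*}
A rotated gradient is divergence free, so $Z\Delta S=\nabla Z\cdot\nabla S$. Also
\begin{equation*}
|\nabla Z|^{2}-|\nabla S|^{2}=|v\nabla u+u\nabla v|^{2}-|v\nabla u-u\nabla v|^{2}
=4uv\,\nabla u\cdot\nabla v=2Z\Delta Z.
\end{equation*}
These are the imaginary and real parts of (\ref{harmonicmap}).
\end{proof}

\begin{remark}
Equation (\ref{harmonicmap}) says that $W$ is a harmonic map into the right half
plane with the negatively curved metric $|dW|^{2}/\re W$. Distance to the origin
in this metric is comparable to $|W|^{1/2}$, which is what suggests the next
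lemma. Its proof is a direct computation.
\end{remark}

\subsection{The subharmonic function}

\begin{lemma}[Subharmonicity]\label{sub}
With the principal branch of the square root, the function
\begin{equation*}
U\equiv3\re\sqrt{W}-2\sqrt{Z}
\end{equation*}
is subharmonic in the upper half plane, and $U\geq\sqrt{Z}$.
\end{lemma}

\begin{proof}
The lower bound holds because $\re\sqrt{W}=\sqrt{(|W|+Z)/2}\geq\sqrt{Z}$. From
(\ref{harmonicmap}) we obtain
\begin{align}
\Delta\sqrt{Z}&=\frac{\Delta Z}{2Z^{1/2}}-\frac{|\nabla Z|^{2}}{4Z^{3/2}}
=-\frac{|\nabla S|^{2}}{4Z^{3/2}},\label{lapZ}\\
\Delta\sqrt{W}&=\frac{\Delta W}{2W^{1/2}}-\frac{\nabla W\cdot\nabla W}{4W^{3/2}}
=\frac{iS}{4ZW^{3/2}}\,\nabla W\cdot\nabla W.\label{lapW}
\end{align}
Write $W=|W|e^{i\varphi}$ with $|\varphi|<\frac{\pi}{2}$. Where $\varphi=0$ we
have $\Delta\sqrt{W}=0$, and so $\Delta U\geq0$. Where $\varphi\neq0$ we take real
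parts in (\ref{lapW}) and complete the square:
\begin{align*}
\Delta\re\sqrt{W}
&=\frac{\tan\varphi}{4|W|^{3/2}}\left\{\sin\tfrac{3\varphi}{2}
\left(|\nabla Z|^{2}-|\nabla S|^{2}\right)-2\cos\tfrac{3\varphi}{2}\,\nabla Z\cdot\nabla S\right\}\\
&=\frac{\tan\varphi}{4|W|^{3/2}\sin\frac{3\varphi}{2}}
\left\{\left|\sin\tfrac{3\varphi}{2}\,\nabla Z-\cos\tfrac{3\varphi}{2}\,\nabla S\right|^{2}
-|\nabla S|^{2}\right\}\\
&\geq-\frac{\sin\varphi\sqrt{\cos\varphi}}{\sin\frac{3\varphi}{2}}\cdot
\frac{|\nabla S|^{2}}{4Z^{3/2}}.
\end{align*}
In the last line we used that $\tan\varphi$ and $\sin\frac{3\varphi}{2}$ have the
same sign, and that $Z=|W|\cos\varphi$.

Put $y=\cos^{2}\frac{\varphi}{2}\in(\frac12,1)$. Then
$\sin\frac{3\varphi}{2}=(4y-1)\sin\frac{\varphi}{2}$, and
\begin{equation*}
\frac{\sin\varphi\sqrt{\cos\varphi}}{\sin\frac{3\varphi}{2}}
=\frac{2\sqrt{y(2y-1)}}{4y-1}\leq\frac23,
\end{equation*}
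because $(4y-1)^{2}-9y(2y-1)=(1-y)(1+2y)\geq0$. Together with (\ref{lapZ}) this
gives $3\Delta\re\sqrt{W}\geq2\Delta\sqrt{Z}$, which is $\Delta U\geq0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pointwise}]
Let $\mathbb{P}$ denote the normalized Poisson extension to the upper half plane.
Since $U$ is bounded and subharmonic,
$U(z+ir)\leq\mathbb{P}[U(\cdot+ir)](z)$ for $r>0$. By (\ref{boundary}),
$U(x+ir)$ tends to $3\sqrt{\pi|s(x)|/2}$ for almost every $x$ as $r\to0$. Hence
\begin{equation*}
\sqrt{Z(x+it)}\leq U(x+it)\leq3\sqrt{\tfrac{\pi}{2}}\ \mathbb{P}\big[\sqrt{|s|}\big](x+it)
\leq3\sqrt{\tfrac{\pi}{2}}\ M\sqrt{|s|}\,(x).
\end{equation*}
If $I$ is an interval of length $t$ containing $x$, then
$\langle\mu\rangle_{I}\leq2u(x+it)$ and $\langle\nu\rangle_{I}\leq2v(x+it)$. Thus
$\mathcal{M}(\mu,\nu)(x)\leq4\sup_{t>0}Z(x+it)$, which proves the pointwise bound.
The integral bound follows since $M$ is bounded on $L^{2}(dx)$.
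\end{proof}

\section{Necessity of the maximal inequality}

\subsection{Proof of Theorem \ref{converse}}

We may assume $\mu,\nu\neq0$. Write $\Lambda=\Lambda(\mu,\nu)$. By
(\ref{duality}) and Proposition \ref{pointwise}, there is $A\in\mathcal{X}$ with
$\|A'\|_{\infty}\leq1$ and
\begin{equation*}
|\langle C_{A}\mu,\nu\rangle|\geq\frac12\|s\|_{L^{1}}\geq\frac{\Lambda}{2C_{1}}.
\end{equation*}
By Lemma \ref{upper} and \cite{CoMcMe}, there is an absolute constant $C_{0}$
such that
\begin{equation}\label{complexbound}
|\langle H_{B}\mu,\nu\rangle|\leq C_{0}\Lambda\qquad
\text{for all complex }B\text{ with }\|B'\|_{\infty}\leq\tfrac12 .
\end{equation}
The function $\phi(\tau)\equiv\langle H_{\tau A}\mu,\nu\rangle$ is holomorphic
near the disk $|\tau|\leq\frac12$, is bounded there by $C_{0}\Lambda$, and has
$\phi'(0)=-\langle C_{A}\mu,\nu\rangle$. Cauchy's estimates give
\begin{equation*}
|\phi(\tau)-\phi(0)-\tau\phi'(0)|\leq C_{0}\Lambda\sum_{k\geq2}(2|\tau|)^{k}
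\leq8C_{0}\Lambda|\tau|^{2},\qquad|\tau|\leq\tfrac14 .
\end{equation*}
Therefore $|\phi(\tau)-\phi(0)|\geq|\tau|\Lambda/(4C_{1})$ whenever
$|\tau|\leq\varepsilon_{0}\equiv\min\{\frac{1}{16},\frac{1}{32C_{0}C_{1}}\}$.
\qed

\subsection{Uniform and generic hypotheses}

Let $f,g$ be as in (\ref{norm}), normalized so that
$\|f\|_{L^{p}(\sigma)}=\|g\|_{L^{p'}(\omega)}=1$. Put $\mu=|f|\sigma$,
$\nu=|g|\omega$ and $\Lambda=\Lambda(\mu,\nu)=\Lambda(f\sigma,g\omega)$. Theorem
\ref{converse} with $\tau=\zeta\min\{\varepsilon,\varepsilon_{0}\}$ gives
\begin{equation}\label{lower}
\varepsilon\Lambda\lesssim\sup_{A\in\mathcal{X}:\ \|A'\|_{\infty}\leq\varepsilon}
|\langle H_{\zeta A}\mu,\nu\rangle|,\qquad0<\varepsilon\leq\tfrac12 .
\end{equation}
This proves the lower bound in (\ref{quant}).

Suppose that (3) holds. The linear functionals
$A\mapsto\langle C_{A}\mu,\nu\rangle$ on $\mathcal{X}$ are continuous, and they
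are pointwise bounded as $f$ and $g$ vary. By the uniform boundedness principle
their norms are bounded, and Theorem \ref{converse} gives (5).

Suppose that (2) holds, and let $\mathcal{B}$ be the ball appearing there. The
sets $\{A\in\mathcal{B}:\mathfrak{N}_{H_{\zeta A}}(\sigma,\omega)\leq N\}$,
$N\in\mathbb{N}$, are closed in $\mathcal{B}$, since the left side of
(\ref{norm}) is continuous in $A$. So one of them contains a ball, with center
$A_{0}$ and radius $r<\frac18$ say. For $A\in\mathcal{B}$ consider the holomorphic
function
\begin{equation*}
\psi(\tau)\equiv\left\langle H_{\zeta(A_{0}+\tau(A-A_{0}))}\mu,\nu\right\rangle,
\qquad|\tau|\leq\tfrac32 .
\end{equation*}
By (\ref{complexbound}) we have $|\psi|\leq C_{0}\Lambda$ on this disk, while
$|\psi|\leq N$ on the segment $[-r,r]$. The two constants theorem gives
\begin{equation*}
|\langle H_{\zeta A}\mu,\nu\rangle|=|\psi(1)|\leq N^{\eta}(C_{0}\Lambda)^{1-\eta},
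\end{equation*}
where $\eta=\eta(r)>0$ is the harmonic measure at $1$ of the segment in the slit
disk. Now (\ref{lower}) with $\varepsilon=\frac{1}{16}$ yields
$\Lambda\lesssim N^{\eta}\Lambda^{1-\eta}$. Since $\Lambda$ is finite, it is
bounded independently of $f$ and $g$. This is (5).

Finally, (1) implies the case $\zeta=1$ of (2) by (\ref{push}), and hence it
implies (5).

\section{Stopping cubes and the geometric conditions}

The following proposition completes the proof of Theorem \ref{main}. It holds in
every dimension.

\begin{proposition}\label{geom}
Suppose that $\sigma$ and $\omega$ are measures on $\R^{n}$ with no common point
masses. Then (\ref{maxineq}) holds for all $f\in L^{p}(\sigma)$ and
$g\in L^{p'}(\omega)$ with constant $C_{n}\mathfrak{M}(\sigma,\omega)$, and
$\mathfrak{M}(\sigma,\omega)\approx\mathfrak{G}+\mathfrak{G}^{\ast}$.
\end{proposition}

\subsection{Reduction to positive dyadic operators}

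Call a finitely supported nonnegative sequence $c=\{c_{L}\}_{L\in\mathcal{D}}$
\emph{Carleson} if $\sum_{L\subset J}c_{L}|L|\leq|J|$ for all $J\in\mathcal{D}$.
For any numbers $a_{L}\geq0$ we have the familiar identity
\begin{equation}\label{tent}
\sup_{c}\sum_{L}c_{L}a_{L}|L|=\int\sup_{L}a_{L}\one_{L}\,dx .
\end{equation}
The inequality $\leq$ follows by integrating
$\sum_{a_{L}>t}c_{L}|L|\leq|\bigcup_{a_{L}>t}L|$ in $t$. For the reverse, take
finitely many cubes, partition their union into sets $E_{L}\subset L$ on which the
maximum equals $a_{L}$, and put $c_{L}=|E_{L}|/|L|$.

Let $T_{c}(f\sigma)\equiv\sum_{L}c_{L}\langle f\sigma\rangle_{L}\one_{L}$, and let
$\|T_{c}\|$ be its norm from $L^{p}(\sigma)$ to $L^{p}(\omega)$. The kernel of
$T_{c}$ is bounded, so Lemma \ref{colour} and (\ref{tent}) give
$\|T_{c}\|\leq4\mathfrak{M}$. On the other hand, $\mathcal{M}$ is dominated by the
sum of its dyadic versions over $3^{n}$ adjacent grids. So (\ref{tent}) gives
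(\ref{maxineq}) for all $f,g$ with constant
$C_{n}\sup_{\mathcal{D},c}\|T_{c}\|$. This proves the first assertion of the
proposition, and shows that
\begin{equation}\label{Tc}
\mathfrak{M}\approx\sup_{\mathcal{D},c}\|T_{c}\| .
\end{equation}
From now on we write $m_{J}\equiv\lambda(J)/|J|_{\omega}$.

\subsection{Sufficiency}

The testing theorem for positive dyadic operators (\cite{NaTrVo} for $p=2$, and
\cite{LaSaUr1} in general) states that
\begin{equation*}
\|T_{c}\|\approx\sup_{I\in\mathcal{D}}|I|_{\sigma}^{-\frac1p}
\Big\|\sum_{L\subset I}c_{L}\langle\sigma\rangle_{L}\one_{L}\Big\|_{L^{p}(\omega)}
+\sup_{I\in\mathcal{D}}|I|_{\omega}^{-\frac{1}{p'}}
\Big\|\sum_{L\subset I}c_{L}\langle\omega\rangle_{L}\one_{L}\Big\|_{L^{p'}(\sigma)} .
\end{equation*}
We also use the inequality of Cascante, Ortega and Verbitsky
\cite[Proposition 2.2]{CaOrVe}: for $a_{L}\geq0$,
\begin{equation*}
\Big\|\sum_{L\subset I}a_{L}\one_{L}\Big\|_{L^{p}(\omega)}\leq C_{p}
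\Big\|\sup_{J\subset I}\frac{\one_{J}}{|J|_{\omega}}
\sum_{L\subset J}a_{L}|L|_{\omega}\Big\|_{L^{p}(\omega)} .
\end{equation*}
For $a_{L}=c_{L}\langle\sigma\rangle_{L}$ the inner sum is
$\sum_{L\subset J}c_{L}z_{L}|L|$, which is at most $\lambda(J)$ by (\ref{tent}).
So the first testing constant is at most $C_{p}\mathfrak{G}$. The second is
symmetric, and (\ref{Tc}) gives
$\mathfrak{M}\lesssim\mathfrak{G}+\mathfrak{G}^{\ast}$.

\subsection{Necessity}

Suppose that $\mathfrak{M}<\infty$, so that every $\lambda(J)$ is finite. Fix
$I\in\mathcal{D}$. All cubes below are dyadic subcubes of $I$. We need a single
Carleson family that captures $\lambda(J)$ for all the relevant $J$ at once.

When $m_{J}>0$, define $k(J)\in\mathbb{Z}$ by $2^{k(J)}<m_{J}\leq2^{k(J)+1}$. Let
$\mathcal{F}$ consist of those $J$ with $m_{J}>0$ such that
$m_{J'}\leq2^{k(J)}$ whenever $J\subsetneq J'\subset I$. Then $k$ increases
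strictly down the tree $\mathcal{F}$, so the cubes of $\mathcal{F}$ with a given
value of $k$ are disjoint. Given any $J$ with $m_{J}>0$, the largest
$J'\supset J$ with $m_{J'}>2^{k(J)}$ belongs to $\mathcal{F}$. Hence
\begin{equation}\label{Fsup}
\sup_{J\subset I}m_{J}\one_{J}\leq2\sup_{J\in\mathcal{F}}m_{J}\one_{J}.
\end{equation}

For a cube $R$ and $i\in\mathbb{Z}$, let $\mathcal{L}_{i}(R)$ be the set of
maximal cubes $L\subset R$ with $z_{L}>4^{i}$. Each of them has
$|L|<2^{-i}(|L|_{\sigma}|L|_{\omega})^{1/2}$. So by Cauchy-Schwarz,
\begin{equation}\label{weak}
\sum_{L\in\mathcal{L}_{i}(R)}|L|\leq2^{-i}\sqrt{z_{R}}\,|R| .
\end{equation}
For $J\in\mathcal{F}$ set
\begin{equation*}
b_{J}\equiv\frac{\lambda(J)}{8|J|},\qquad
\mathcal{S}_{J}\equiv\bigcup_{4^{i}\geq b_{J}}\mathcal{L}_{i}(J),\qquad
\mathcal{S}\equiv\bigcup_{J\in\mathcal{F}}\mathcal{S}_{J}.
\end{equation*}
The set where the integrand of $\lambda(J)$ is at most $4b_{J}$ contributes at
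most $\frac12\lambda(J)$. At almost every other point, the integrand lies in some
$(4^{i},4^{i+1}]$ with $4^{i}>b_{J}$, and so is at most
$4\sum_{L\in\mathcal{S}_{J}}z_{L}\one_{L}$. Thus
\begin{equation}\label{capture}
\lambda(J)\leq8\sum_{L\in\mathcal{S}_{J}}z_{L}|L|,\qquad J\in\mathcal{F}.
\end{equation}

We claim that
\begin{equation}\label{carleson}
\sum_{L\in\mathcal{S}:\ L\subset R}|L|\lesssim|R|\qquad\text{for every cube }R.
\end{equation}
First consider the cubes $L\subsetneq R$ that lie in $\mathcal{S}_{J}$ for some
$J\supset R$. By maximality, each belongs to $\mathcal{L}_{i}(R)$ for some $i$
with $4^{i}\geq z_{R}$. By (\ref{weak}) their total measure is at most $2|R|$.

Apart from $R$ itself, the remaining cubes come from $J\in\mathcal{F}$ with
$J\subsetneq R$. Since $z_{J}/b_{J}=8\langle\sigma\rangle_{J}/m_{J}$, (\ref{weak})
gives
\begin{equation*}
\sum_{L\in\mathcal{S}_{J}}|L|\leq2\sqrt{z_{J}/b_{J}}\,|J|
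\lesssim2^{-k(J)/2}\,|J|_{\sigma}^{1/2}|J|^{1/2}.
\end{equation*}
Let $J_{0}$ be maximal among these $J$. Apply Cauchy-Schwarz for each value of
$k$, and use $\langle\sigma\rangle_{J_{0}}\leq m_{J_{0}}\leq2^{k(J_{0})+1}$, to get
\begin{equation*}
\sum_{J\in\mathcal{F}:\ J\subset J_{0}}\ \sum_{L\in\mathcal{S}_{J}}|L|
\lesssim\sum_{k\geq k(J_{0})}2^{-k/2}\langle\sigma\rangle_{J_{0}}^{1/2}|J_{0}|
\lesssim|J_{0}| .
\end{equation*}
Summing over the disjoint cubes $J_{0}$ proves (\ref{carleson}).

Let $h\equiv\sum_{L\in\mathcal{S}}\langle\sigma\rangle_{L}\one_{L}$. By
(\ref{carleson}), (\ref{Tc}) and monotone convergence,
$\|h\|_{L^{p}(\omega)}\lesssim\mathfrak{M}|I|_{\sigma}^{1/p}$. By
(\ref{capture}), $m_{J}\leq8|J|_{\omega}^{-1}\int_{J}h\,d\omega$ for
$J\in\mathcal{F}$. Now (\ref{Fsup}) and the dyadic maximal theorem for $\omega$
give $\mathfrak{G}\lesssim\mathfrak{M}$. The bound for $\mathfrak{G}^{\ast}$ is
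symmetric. This completes the proof of Proposition \ref{geom}, and hence of
Theorem \ref{main}. \qed

\section{Transference to the Riesz transforms}

Here we prove Theorem \ref{transfer}. We begin with a standard observation. If
$\sigma_{1},\omega_{1}$ are weights on $\R$, regarded also as weights on $\R^{n}$
that depend only on $x_{1}$, then
\begin{equation}\label{descent}
\mathfrak{N}_{H}(\sigma_{1},\omega_{1})\leq C_{n}\mathfrak{N}_{R_{1}^{0}}(\sigma_{1},\omega_{1}).
\end{equation}
To see this for $n\geq2$, test on $f(y_{1})\one_{B}(y')$ and
$g(x_{1})\one_{B}(x')$, where $B$ is a closed ball in $\R^{n-1}$. As its radius
tends to infinity,
\begin{equation*}
\frac{1}{|B|}\iint_{B\times B}\frac{t\,dx'\,dy'}{(t^{2}+|x'-y'|^{2})^{\frac{n+1}{2}}}
\longrightarrow\frac{c_{n}}{t},\qquad t=x_{1}-y_{1}\neq0.
\end{equation*}
The left side is at most $c_{n}/|t|$ in absolute value, so (\ref{descent}) follows
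by dominated convergence.

Fix a cube $Q_{0}$ and let $\gamma:[0,1]\to\overline{Q_{0}}$ be a Hilbert curve
(see e.g. \cite{Mil}). It is continuous. For each $k\geq0$ it maps the intervals
$[j2^{-nk},(j+1)2^{-nk}]$ onto the closed dyadic subcubes of $Q_{0}$ of generation
$k$, one interval to each cube. It carries $dx$ on each such interval to
$dx/|Q_{0}|$ on the corresponding cube. Extend $\gamma$ to $\R$ so that it is even
and has period $2$.

Let $I$ be an interval with $2^{-n(k+1)}<|I|\leq2^{-nk}$ for some $k\geq0$. It
lies in two consecutive intervals of generation $k$, whose images are equal or
touching cubes. These lie in a closed cube $Q^{\ast}$ of twice their side length,
and $|Q^{\ast}|/|Q_{0}|\leq4^{n}|I|$. Hence
\begin{equation*}
\langle h\circ\gamma\rangle_{I}\leq2\cdot4^{n}\langle h\rangle_{Q^{\ast}},\qquad h\geq0 .
\end{equation*}
If $|I|>1$ the same holds with $Q^{\ast}=\overline{Q_{0}}$, since $I$ is covered
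by at most $3|I|$ intervals $[j,j+1]$.

Now let $\Omega(x)=x+A(x)$ with $A\in\mathcal{X}$ and
$\|A'\|_{\infty}\leq\frac12$. Since $\frac12\leq\Omega'\leq\frac32$, the map
$\Phi(x)\equiv\gamma(\Omega^{-1}x_{1})$ is $6\cdot4^{n}$-regular. The measure
$\Omega_{\ast}(\sigma\circ\gamma\,dx)$ has density at most
$2\,\sigma\circ\gamma\circ\Omega^{-1}$, and likewise for $\omega$. The norm
constant is monotone in each measure. So (\ref{push}), (\ref{descent}) and the
hypothesis give
$\mathfrak{N}_{H_{A}}(\sigma\circ\gamma,\omega\circ\gamma)\lesssim N$. By
(\ref{quant}), $\mathfrak{M}(\sigma\circ\gamma,\omega\circ\gamma)\lesssim N$.

For $f,g\geq0$, apply the first assertion of Proposition \ref{geom} to
$\one_{[0,1]}f\circ\gamma$ and $\one_{[0,1]}g\circ\gamma$. Keeping only the
intervals that correspond to dyadic subcubes $L$ of $Q_{0}$, we obtain
\begin{equation*}
\int_{Q_{0}}\sup_{L\subset Q_{0}}\langle f\sigma\rangle_{L}\langle g\omega\rangle_{L}\one_{L}\,dx
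\lesssim N\|f\one_{Q_{0}}\|_{L^{p}(\sigma)}\|g\one_{Q_{0}}\|_{L^{p'}(\omega)} .
\end{equation*}
Sum over the cubes $Q_{0}\in\mathcal{D}$ of a fixed size using H\"{o}lder's
inequality, and let the size tend to infinity. Summing over $3^{n}$ adjacent grids
gives $\mathfrak{M}(\sigma,\omega)\lesssim N$. Lemma \ref{upper} then bounds every
Calder\'{o}n-Zygmund operator. \qed

\section{Necessity of the energy conditions}

Here we prove Theorem \ref{energy}. The idea is to translate the contents of the
quasicubes $J$ independently of one another, and to use the identity
\begin{equation}\label{div}
\sum_{j=1}^{n}\partial_{j}K_{j}(x)=(\alpha-1)|x|^{\alpha-n-1}.
\end{equation}
We may assume that $\mathcal{J}$ is finite and that $h$ is bounded with compact
support. For $J\in\mathcal{J}$ choose a function $\psi_{J}$ that equals $\ell(J)$
on $J$, vanishes outside $2J$, and has Lipschitz constant at most
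$C_{2}=C_{2}(\Omega_{0})$. At most $2\beta$ of the $\psi_{J}$ are nonzero at $x$
or at $y$. So any sum $\sum_{J}s_{J}\psi_{J}$ with $|s_{J}|\leq1$ has Lipschitz
constant at most $2\beta C_{2}$.

Let $\{r_{J}\}$ be independent random signs, and let $t>0$ be small. Define
\begin{equation*}
\Omega_{j}\equiv\mathrm{id}+t\Big(\sum_{J}r_{J}\psi_{J}\Big)e_{j},\qquad
T_{j}(x,y)\equiv K_{j}(\Omega_{j}x-\Omega_{j}y).
\end{equation*}
If $2\beta C_{2}t\leq\varepsilon$, then
$\mathfrak{N}_{T_{j}}(\sigma,\omega)\leq N$ for every choice of signs.

Let $x\in J$ and $y\notin2J$. Then
$\Omega_{j}x-\Omega_{j}y=x-y+t(r_{J}\ell(J)+b)e_{j}$, where $b$ is independent of
$r_{J}$ and $|s\ell(J)+b|\leq2\beta C_{2}|x-y|$ for $|s|\leq1$. Hence
\begin{align*}
\mathbb{E}\left[r_{J}T_{j}(x,y)\right]
&=\frac{t\ell(J)}{2}\,\mathbb{E}\int_{-1}^{1}
\partial_{j}K_{j}\big(x-y+t(s\ell(J)+b)e_{j}\big)\,ds\\
&=t\ell(J)\left\{\partial_{j}K_{j}(x-y)+O\left(t\beta C_{2}|x-y|^{\alpha-n-1}\right)\right\}.
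\end{align*}
Sum in $j$ and use (\ref{div}). For a sufficiently small $t$, which we now fix,
\begin{equation}\label{reversal}
\operatorname{sgn}(\alpha-1)\sum_{j=1}^{n}\mathbb{E}\left[r_{J}T_{j}(x,y)\right]
\geq\frac{t|\alpha-1|}{2}\,\frac{\ell(J)}{|x-y|^{n+1-\alpha}},
\qquad x\in J,\ y\notin2J .
\end{equation}

Given numbers $a_{J}\geq0$, let
\begin{equation*}
k_{j}(x,y)\equiv\sum_{J}r_{J}a_{J}\one_{J}(x)\one_{(2J)^{c}}(y)\,h(y)\,T_{j}(x,y).
\end{equation*}
This kernel is bounded and vanishes on the diagonal. By (\ref{reversal}),
\begin{equation*}
\sum_{J}a_{J}\mathrm{P}^{\alpha}\left(J,\one_{(2J)^{c}}h\sigma\right)|J|_{\omega}
\lesssim\sum_{j=1}^{n}\mathbb{E}\left|\iint k_{j}\,d\sigma\,d\omega\right| .
\end{equation*}
For disjoint compact sets $E,E'$ we have
\begin{equation*}
\int_{E'}\int_{E}k_{j}\,d\sigma\,d\omega
=\Big\langle T_{j}(\one_{E}h\sigma),\one_{E'}\sum_{J}r_{J}a_{J}\one_{J}\,\omega\Big\rangle
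-\sum_{J}r_{J}a_{J}\big\langle T_{j}(\one_{E\cap2J}h\sigma),\one_{E'\cap J}\,\omega\big\rangle .
\end{equation*}
By the bounded overlap and Cauchy-Schwarz, each of the two terms is at most
\begin{equation*}
N\sqrt{\beta}\,\|h\|_{L^{2}(\sigma)}\Big(\sum_{J}a_{J}^{2}|J|_{\omega}\Big)^{1/2}
\end{equation*}
in absolute value. Lemma \ref{colour} and duality in $\{a_{J}\}$ now give
(\ref{pivotal}).

Finally, the families of quasicubes in the deep and refined quasienergy conditions
have doubles with bounded overlap, by \cite[Section 3.1]{SaShUr}. The energy
factor $\ell(J)^{-2}\|\mathsf{P}_{J}^{\omega}\mathbf{x}\|_{L^{2}(\omega)}^{2}$
appearing there is at most $C|J|_{\omega}$. So both conditions follow from
(\ref{pivotal}) with $h=\one_{I}$. The dual conditions follow too, since the
kernels are odd and the hypothesis is therefore symmetric in $\sigma$ and
$\omega$. \qed

\end{document}
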